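\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\rb}{\overline\rho}

\title{Modularity of elliptic curves over all number fields,\\ assuming the existence of Galois representations}
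\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every elliptic curve over every number field is modular, provided that the ordinary cohomology of $\PGL_2$ carries the expected Galois representations. This hypothesis is open in general, so the theorem is conditional. We assume nothing about the curve, its residual modularity, or the vanishing of torsion cohomology.
\end{abstract}

\section{Introduction}

In this paper we study the modularity of elliptic curves over an arbitrary number field $K$, such as $\Q(\sqrt[3]{2})$. We call $E/K$ modular if it has complex multiplication, or if its $L$-function is that of a cohomological cuspidal automorphic representation of $\GL_2(\A_K)$.

Any proof along the lines of Wiles \cite{Wil} needs two inputs: Galois representations attached to cohomology classes, and a source of residual modularity. Our result is that the first input suffices. For an odd prime $\ell$, write $\mathrm G(\ell)$ for Conjecture \ref{conj} below. It asserts that cohomological cusp forms on $\GL_2$, and the ordinary $\ell$-adic Hecke algebras of $\PGL_2$, have Galois representations with the expected local behaviour.

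\begin{theorem}[Theorem \ref{main}]\label{intro}
Suppose that $\mathrm G(\ell)$ holds for every odd prime $\ell$. Then every elliptic curve over every number field is modular.
\end{theorem}

This falls short of the modularity conjecture itself. We do not prove $\mathrm G(\ell)$ over any new field, and so we do not prove any new curve modular unconditionally.

The closest conditional result is due to Calegari and Geraghty \cite{CG}. They obtain \emph{potential} modularity over all number fields from a conjecture that includes both the existence of Galois representations and a vanishing statement for mod $\ell$ cohomology. An ordinary form of their conjecture is studied in \cite{KT}.

Unconditional results are known over special fields. Over CM fields the Galois representations were constructed in \cite{HLTT, Sch}. Potential modularity was proved in \cite{ACC, BCGP}, and modularity of many curves in \cite{AKT, CN}. Whitmore \cite{Whi} treats a positive proportion of curves over quadratic extensions of totally real fields. Recent preprints announce the modularity of all elliptic curves over imaginary quadratic fields \cite{OAI}, and over totally real fields and CM fields not containing $\zeta_5$ \cite{LH}. None of these results applies to a complex cubic field.

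The proof links $E$, over a soluble extension, to a cusp form induced from a Hecke character. There are five congruences:
\[
H^1(E)\ \overset{p}{\equiv}\ V_p\ \overset{3}{\equiv}\ V_{3p}\ \overset{p}{\equiv}\ V_3\ \overset{7}{\equiv}\ H^1(A)\ \overset{3}{\equiv}\ \Ind\psi .
\]
Here $p$ is a large prime, the $V_d$ are rank $2$ pieces of the cohomology of a cyclic cover of $E$, and $A$ is another elliptic curve. The construction of this chain, including the ordinarity and residual irreducibility needed at each step, is unconditional.

The last congruence deals with the difficulty stressed in \cite{AKT}: the Langlands--Tunnell theorem gives a form that is not cohomological. Suppose that a residual representation of $G_L$ is induced from $L(\sqrt D)$, and let $M=\Q(\sqrt d)$ be imaginary quadratic. Over $L'=L(\sqrt{Dd})$ the same representation is induced from $L'M$, so it lifts to a cohomological CM form. This step is not available in \cite{AKT}, because $L'$ is seldom a CM field.

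\subsection*{Structure of this paper}
In \S\ref{s2} we state the conjecture, and in \S\ref{s3} we deduce an automorphy lifting theorem from it. The last two congruences are constructed in \S\ref{s4}, and the first three in \S\ref{s5}. We prove Theorem \ref{intro} in \S\ref{s6}.

\subsection{Acknowledgments}
Section \ref{s3} adapts \cite[Appendix A]{AKT}, which rests on \cite{CG, KT, ACC}. The use of lines meeting the Klein quartic goes back to Manoharmayum \cite{Man}. Propagating modularity by changing the order of a local monodromy one prime at a time is an idea of Darmon \cite{Dar}; see also \cite{MPV}. We understand that a switch between two primes, with $E[p]$ held fixed in a family of covers, underlies \cite{OAI}. We have not seen the proofs in \cite{OAI, LH}, and we claim no priority for the construction in \S\ref{s5}. Our contribution is to carry the chain, over an arbitrary field and using only ordinary representations, to a form that is known to exist.

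\subsection{Notation}
We use the normalizations of \cite[\S1.2]{AKT}. Thus $\epsilon$ is the cyclotomic character, $\Frob_v$ is a geometric Frobenius, and $\iota$ denotes an isomorphism $\overline\Q_\ell\cong\C$. ``Weight $0$'' means cohomological with trivial coefficients. We write $H^1(X)$ for the \'etale cohomology of $X$ over an algebraic closure, so $\det H^1(E)=\epsilon^{-1}$.

A representation $\rho:G_K\to\GL_2(\overline\Q_\ell)$ is \emph{ordinary} if for each $v\mid\ell$ we have
\[
\rho|_{G_{K_v}}\sim\begin{pmatrix}\alpha_v&*\\0&\epsilon^{-1}\beta_v\end{pmatrix}
\]
with $\alpha_v,\beta_v$ of finite order on inertia. It is \emph{automorphic} if, at almost all places, it matches under $\iota$ a cuspidal representation $\pi$ of $\GL_2(\A_K)$ of weight $0$. If one member of a compatible system matches $\pi$, then all do. A \emph{soluble} extension is a tower of cyclic extensions of prime degree.

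\section{Cohomology of locally symmetric spaces}\label{s2}

Let $\ell$ be odd, and let $\cO\subset\overline\Q_\ell$ be a sufficiently large coefficient ring, with uniformizer $\varpi$. Let $K$ be totally complex. Let $S=S_\ell\sqcup R$ be a finite set of finite places, where $S_\ell$ is the set of $\ell$-adic places.

Write $I_v(b,c)\subset\PGL_2(\cO_{K_v})$ for the image of the matrices that are upper triangular mod $\varpi_v^c$ and unipotent mod $\varpi_v^b$. We consider levels $U=\prod U_v$ such that:
\begin{itemize}
\item $I_v(c,c)\subset U_v\subset I_v(0,c)$ for $v\in S_\ell$, for some $c\ge1$;
\item $I_v(1,1)\subset U_v\subset I_v(0,1)$ for $v\in R$;
\item $U_v=\PGL_2(\cO_{K_v})$ for $v\notin S$.
\end{itemize}
Let $\T(U)$ be the Hecke algebra of the ordinary part of the complex computing cohomology of level $U$ with coefficients in $\cO$, as defined in \cite[\S\S5.1--5.2]{AKT}. It contains the operators $\mathsf T_v$ for $v\notin S$. For each $v\in S$ there are characters $\chi_{v,1},\chi_{v,2}:W_{K_v}\to\T(U)^\times$. For $v\in S_\ell$ they are formed from $\mathsf U_v$ and the diamond operators, and for $v\in R$ from the Bernstein subalgebra. In \emph{loc.\ cit.} they are called $\chi_{0,v,i}$ and $t_{v,i}$.

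We call a maximal ideal $\m\subset\T(U)$ non-Eisenstein if there is an absolutely irreducible $\rb_\m$ with $\det(X-\rb_\m(\Frob_v))\equiv X^2-\mathsf T_vX+q_v \pmod\m$ for all $v\notin S$.

\begin{conjecture}[$\mathrm G(\ell)$]\label{conj}\
\begin{enumerate}
\item Let $\pi$ be a cuspidal representation of weight $0$ of $\GL_2$ over any number field. For each $\iota$ there is a semisimple $\ell$-adic representation $r_\iota(\pi)$, unramified at almost all places, that corresponds to $\pi_v$ up to semisimplification at every finite place $v\nmid\ell$.
\item For each totally complex $K$ there is $\delta\ge1$ with the following property. For every $U$ and every non-Eisenstein $\m$, there are an ideal $J$ with $J^\delta=0$ and a continuous representation $\rho_\m:G_K\to\GL_2(\T(U)_\m/J)$, unramified outside $S$, such that:
\begin{enumerate}
\item $\det(X-\rho_\m(\Frob_v))=X^2-\mathsf T_vX+q_v$ for $v\notin S$;
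\item $\det(X-\rho_\m(g))=(X-\chi_{v,1}(g))(X-\chi_{v,2}(g))$ for $v\in S$ and $g\in W_{K_v}$;
\item $(\rho_\m(g_1)-\chi_{v,1}(g_1))(\rho_\m(g_2)-\chi_{v,2}(g_2))=0$ for $v\in S_\ell$ and $g_1,g_2\in W_{K_v}$.
\end{enumerate}
\end{enumerate}
\end{conjecture}

Over CM fields, part 1 is proved in \cite{HLTT, Var}. Part 2 is then the case $n=2$ of \cite[Corollary 5.9]{AKT}, under technical conditions on $K$, $S$ and $\rb_\m$.

\begin{lemma}\label{descent}
Assume $\mathrm G(\ell)$, and let $\rho:G_K\to\GL_2(\overline\Q_\ell)$ be continuous.
\begin{enumerate}
\item Let $L/K$ be soluble, with $\rho|_{G_L}$ irreducible. Then $\rho$ is automorphic if and only if $\rho|_{G_L}$ is.
\item Suppose that $\rho\cong r_\iota(\pi)$. Let $q\ne\ell$ be a prime such that the monodromy operator of $\rho$ is non-zero at every $v\mid q$. Then $\pi$ is $\iota'$-ordinary for every $\iota':\overline\Q_q\cong\C$.
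\end{enumerate}
\end{lemma}

\begin{proof}
For part 1 we may assume that $L/K$ is cyclic of prime degree, and we use \cite{Lan}. If $\rho\cong r_\iota(\pi)$, then $\pi$ has no self-twist by a non-trivial character of $\Gal(L/K)$, so its base change is cuspidal. Conversely, suppose that $\rho|_{G_L}\cong r_\iota(\Pi)$. By strong multiplicity one, $\Pi$ is Galois invariant. It is therefore the base change of a cuspidal $\pi$, which has weight $0$. The representations $\rho$ and $r_\iota(\pi)$ have the same irreducible restriction to $G_L$, so they differ by a character of $\Gal(L/K)$.

In part 2, the semisimplified parameter of $\pi_v$ has the form $\xi\oplus\xi|\cdot|$. As $\pi_v$ is generic, it is a twist of the Steinberg representation. In weight $0$ this implies ordinarity \cite[Lemma 5.1.5]{Ger}.
\end{proof}

\section{An application of the Taylor--Wiles method}\label{s3}

\begin{theorem}\label{lift}
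Assume $\mathrm G(\ell)$, where $\ell\ne5$ is odd. Let $K$ be a number field, and let $\rho:G_K\to\GL_2(\overline\Q_\ell)$ be continuous. Suppose that:
\begin{enumerate}
\item $\rho$ is ordinary and unramified almost everywhere, and $\det\rho=\epsilon^{-1}$.
\item $\rb|_{G_{K(\zeta_\ell)}}$ is absolutely irreducible.
\item $\rb\cong\overline{r_\iota(\pi)}$ for an $\iota$-ordinary cuspidal $\pi$ of weight $0$ and trivial central character.
\end{enumerate}
Then $\rho$ is automorphic.
\end{theorem}

\begin{proof}
We follow the proof of \cite[Theorem A.7]{AKT}, and check each of its inputs over our field.

\emph{Reductions.} Soluble extensions can be chosen with prescribed completions and linearly disjoint from a given field \cite[Lemma 4.1.2]{CHT}. Soluble base change preserves ordinarity \cite[Lemma 5.1.6]{Ger}. By Lemma \ref{descent} we may therefore assume the following.
\begin{itemize}
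\item $\zeta_\ell\in K$. In particular $K$ is totally complex, say of degree $2r$.
\item $\rho$ and $\pi$ are unramified outside $S=S_\ell\sqcup R$. For $v\in S$, $\rb|_{G_{K_v}}$ is trivial and $\pi_v$ has an Iwahori-fixed vector.
\item For $v\in R$, $\rho$ is unipotently ramified at $v$.
\item For $v\in S_\ell$, $[K_v:\Q_\ell]>4$ and $\alpha_v,\beta_v$ are unramified.
\end{itemize}
Let $\Lambda$ be the Iwasawa algebra over $\cO$ of the torsion-free quotient of $\prod_{v\mid\ell}\cO_{K_v}^\times$. It has dimension $1+2r$. For $v\in R$ choose a character $\xi_v$ of $k(v)^\times$ of order $\ell$. Let $x$ denote either $1$ or $\xi=(\xi_v)$.

\emph{Deformation rings.} Consider deformations of determinant $\epsilon^{-1}$ that satisfy the relations (b), (c) of Conjecture \ref{conj} at $S_\ell$, and have inertial characters $x_v^{\pm1}$ at $v\in R$. By \cite[Proposition A.1]{AKT}, the local lifting ring at $v\in S_\ell$ has a unique component dominating weight space, of dimension $4+2[K_v:\Q_\ell]$. Any other component has dimension at most $2+2[K_v:\Q_\ell]$ and lies over the locus where the two inertial characters agree, so it does not contain $\rho$.

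By \cite[Lemma A.2]{AKT}, the lifting ring at $v\in R$ is equidimensional of dimension $4$, with generic points of characteristic $0$. For $x=\xi$ it is irreducible. For $x=1$, each generic point of its special fibre lies on a unique component. These statements are purely local. The completed tensor product $R^{\rm loc}_x$ of the local rings has dimension $1+3|S|+4r$.

By \cite[Lemma A.5]{AKT}, which holds over any number field, there is an integer $q$ with the following property. For every $n$ there is a Taylor--Wiles set $Q_n$ of level $n$ and size $q$ whose dual Selmer group vanishes. We have $\sum_{v\mid\infty}h^0(K_v,\ad^0\rb)=3r$. Hence, by \cite[Proposition A.4]{AKT}, the $S$-framed deformation ring at level $Q_n$ is a quotient of
\[
R_{x,\infty}=R^{\rm loc}_x[[X_1,\dots,X_g]],\qquad g=q-3r-1+|S|.
\]
Let $S_\infty$ be the power series ring over $\Lambda$ in $4|S|-1$ framing variables and $q$ diamond variables. Then
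\begin{equation}\label{dim}
\dim R_{x,\infty}=4|S|+q+r=\dim S_\infty-r .
\end{equation}

\emph{Complexes.} Let $\m$ be the maximal ideal attached to $\pi$, and let $\Delta_n=\prod_{v\in Q_n}k(v)^\times(\ell)$. In \cite[\S A.3]{AKT}, the Hida theory of \cite[\S6]{KT} is used to construct perfect complexes $F_{x,Q_n}$ of $\Lambda[\Delta_n]$-modules. Modulo $\varpi$ they are independent of $x$. Their $\Delta_n$-coinvariants give the complex $F_{x,\emptyset}$, which interpolates ordinary homology localized at $\m$. The deformation rings surject onto their Hecke algebras, modulo ideals of bounded nilpotence degree.

The Hida theory is valid over any number field. The remaining global inputs to the construction are the following three.
\begin{itemize}
\item The Galois representations of \cite[Corollary 5.9]{AKT}. We replace these by part 2 of $\mathrm G(\ell)$, applied with $R\cup Q_n$ in place of $R$.
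\item The vanishing of cohomology localized at $\m$ in degrees above $3r$, at levels that are not neat \cite[Theorem 5.11]{AKT}. Its proof shows that $\mathsf T_v-2$ kills mod $\varpi$ cohomology in these degrees whenever $v$ splits in a certain ray class field. The only property of $K$ that it uses is that $\zeta_\ell\in K$.
\item The description of cohomology in characteristic $0$. By \cite{Har}, non-cuspidal eigensystems come from pairs of algebraic Hecke characters, so they vanish after localization at $\m$. Each cuspidal representation of weight $0$ contributes in exactly the degrees $r,\dots,2r$.
\end{itemize}
Since $\pi$ exists, the weight $0$ specialization of $F_{1,\emptyset}[1/\ell]$ has non-zero cohomology, in an interval of degrees of length $r$.

\emph{Patching.} The abstract construction of \cite[\S6.4]{ACC} now gives perfect $S_\infty$-complexes $C_{1,\infty}$ and $C_{\xi,\infty}$. They agree modulo $\varpi$, and $R_{x,\infty}$ acts on $C_{x,\infty}$ up to a nilpotent ideal. The hypotheses of \cite[Corollary 6.3.9]{ACC} are as follows.
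\begin{itemize}
\item The equality \eqref{dim} holds, and the special fibre has dimension one less.
\item $\Spec R_{\xi,\infty}$ has a unique component of maximal dimension. Each component of maximal dimension of $\Spec R_{1,\infty}/\varpi$ lies in a unique such component of $\Spec R_{1,\infty}$. All other components have dimension less than $\dim S_\infty-r-1$.
\item Some characteristic $0$ specialization of $C_{1,\infty}$ has non-zero cohomology, in an interval of length $r$.
\end{itemize}
All three follow from the preceding paragraphs. The conclusion is that a characteristic $0$ point of the global deformation ring that lies on a component of $\Spec R_{1,\infty}$ of maximal dimension is in the support of the corresponding specialization of $F_{1,\emptyset}$. This applies to $\rho$. Its eigensystem therefore occurs in characteristic $0$ cohomology localized at $\m$, and so it is cuspidal.
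\end{proof}

\section{The 3--7 switch}\label{s4}

The first result of this section is unconditional.

\begin{proposition}\label{cm}
Let $K$ be a number field containing $\zeta_3$, and let $\rb:G_K\to\SL_2(\F_3)$ have image containing the quaternion group $Q_8$. Then there is a soluble extension $L/K$ with $\rb(G_L)=Q_8$ such that $\rb|_{G_L}$ arises from an $\iota$-ordinary cuspidal representation of weight $0$ and trivial central character.
\end{proposition}

\begin{proof}
After a cyclic extension of degree $1$ or $3$, we may assume that $\rb(G_K)=Q_8$. Then $\rb\otimes\overline\F_3$ is induced from a quadratic extension $K(\sqrt D)$. Choose an imaginary quadratic field $M=\Q(\sqrt d)$ in which $3$ splits, and which is not contained in the extension of $K$ cut out by $\rb$. Put $L=K(\sqrt{Dd})$. Then $\rb(G_L)=Q_8$ and $L(\sqrt D)=LM$. So $\rb|_{G_L}\cong\Ind_{G_{LM}}^{G_L}\overline\theta$ for some character $\overline\theta$.

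The quadratic character of $M/\Q$ on $\A_\Q^\times$ and the character $z/|z|$ of $M_\infty^\times$ agree on $\mathbb R^\times$. They therefore extend to a Hecke character of $M$. Its algebraic normalization gives a $3$-adic character $\psi$ of $G_M$ whose induction to $G_\Q$ has determinant $\epsilon^{-1}$ and Hodge--Tate weights $0,1$.

Let $\phi$ be the Teichm\"uller lift of $\overline\theta/\overline\psi|_{G_{LM}}$. Since $\det\rb=\overline\epsilon^{-1}$, the composite of $\phi$ with the transfer from $G_L^{\rm ab}$ is trivial. Hence $\Ind_{G_{LM}}^{G_L}(\psi\phi)$ lifts $\rb|_{G_L}$ and has determinant $\epsilon^{-1}$. It is irreducible, so quadratic automorphic induction attaches to it a cuspidal $\pi$ of weight $0$. Each $v\mid3$ splits in $LM$, and at one of the two places above $v$ all Hodge--Tate weights of $\psi\phi$ are $0$. Thus $\pi_v$ is a principal series with a unit $\mathsf U_v$-eigenvalue.
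\end{proof}

\begin{corollary}\label{three}
Assume $\mathrm G(3)$. Let $A$ be an elliptic curve over a number field $K$, with potentially ordinary or potentially multiplicative reduction at every $v\mid3$. If the image of $G_{K(\zeta_3)}$ on $A[3]$ contains $Q_8$, then $H^1(A)$ is automorphic.
\end{corollary}

\begin{proof}
Apply Proposition \ref{cm} over $K(\zeta_3)$, then Theorem \ref{lift} over $L$, and then Lemma \ref{descent}.
\end{proof}

We use Hilbert's irreducibility theorem in the following form \cite[\S\S3.3, 3.5]{Ser}.

\begin{lemma}\label{hilbert}
Let $Y$ be a smooth, geometrically irreducible variety over a number field $K$, with a dominant, generically finite map to $\PP^n$ of degree $e$. Suppose given finitely many finite local systems on $Y$, and non-empty open sets $\Omega_v\subset\PP^n(K_v)$ for finitely many places $v$. Then there is a point of $\PP^n(K)$, lying in every $\Omega_v$, whose fibre is a single closed point $y$ of degree $e$, and such that the image of $G_{K(y)}$ on each local system contains the geometric monodromy group.
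\end{lemma}

\begin{proposition}\label{seven}
Assume $\mathrm G(3)$ and $\mathrm G(7)$. Let $K$ contain $\zeta_{21}$. Let $\rho:G_K\to\GL_2(\overline\Q_7)$ be ordinary and unramified almost everywhere, with $\det\rho=\epsilon^{-1}$ and $\rb(G_K)=\SL_2(\F_7)$. Then $\rho$ is automorphic.
\end{proposition}

\begin{proof}
The group $\SL_2(\F_7)$ is perfect, so soluble extensions do not change the image of $\rb$. By Lemma \ref{descent}, we may assume that $\rb|_{G_{K_v}}$ is trivial for all $v\mid21$.

Let $X$ be the compactified moduli space of elliptic curves $A$ with a symplectic isomorphism $H^1(A,\F_7)\cong\rb$. Its canonical embedding is a quartic in $\PP^2_K$. For $v\mid21$, the curve $X_{K_v}$ is the Klein quartic $x^3y+y^3z+z^3x=0$, whose cusps are its flexes \cite{Elk}. The line $x=0$ meets it only in cusps. Hence every line in a small neighbourhood $\Omega_v$ of this line meets $X(\overline K_v)$ only in points with $|j|_v>1$.

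Let $Y$ be the variety of pairs consisting of a non-cuspidal point of $X$ and a line through it. It is a $\PP^1$-bundle over the open modular curve, so the geometric monodromy on the $3$-torsion of the universal curve is $\SL_2(\F_3)$. It has degree $4$ over the dual plane. Lemma \ref{hilbert} gives a quartic extension $K'/K$ and an elliptic curve $A/K'$ such that:
\begin{itemize}
\item $H^1(A,\F_7)\cong\rb|_{G_{K'}}$;
\item $A$ has potentially multiplicative reduction above $3$ and $7$;
\item $G_{K'}$ acts on $A[3]$ through the whole of $\SL_2(\F_3)$.
\end{itemize}

Let $L$ be the Galois closure of $K'/K$. It is soluble over $K$, and $\Gal(L/K')$ embeds in $S_3$. A quotient of $\SL_2(\F_3)$ of order at most $6$ has order $1$ or $3$. So the image of $G_L$ on $A[3]$ contains $Q_8$.

By Corollary \ref{three}, $H^1(A_L)$ is automorphic. By Lemma \ref{descent}(2), the associated representation is ordinary at $7$. Theorem \ref{lift} now shows that $\rho|_{G_L}$ is automorphic, and Lemma \ref{descent}(1) finishes the proof.
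\end{proof}

\section{The $p$--3 switch}\label{s5}

Everything in this section is unconditional. Let $N\ge3$ be odd, and let $E$ be an elliptic curve over a number field $K$ containing $\mu_N$.

For $P\in E$ with $2NP\ne0$, let $f_P$ be the function on $E$ with $f_P(0)=1$ and divisor
\[
(NP)-(-NP)-N\big((P)-(-P)\big).
\]
The function $f_P(x)f_P(-x)$ has no zeros or poles, so it equals $1$. Let $C_P$ be the smooth projective curve $y^N=f_P(x)$. It is a $\mu_N$-cover of $E$, totally ramified over $\pm NP$ and \'etale over $U_P=E-\{\pm NP\}$. It has genus $N$, so $\Jac C_P$ is isogenous to $E\times B_P$ with $\dim B_P=N-1$. These objects form smooth families over a non-empty open subset $E^\circ\subset E$.

For a character $\chi$ of $\mu_N$, let $\cL_\chi$ be the corresponding rank one local system on $U_P$. For $\chi\ne1$ with values in $\C$, put
\[
V_\chi(P)=H^1(C_P)^\chi=H^1_c(U_P,\cL_\chi).
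\]
As $\iota$ varies this is a compatible system. It has rank $2$, because $U_P$ has Euler characteristic $-2$ and $H^0_c=H^2_c=0$.

\begin{lemma}\label{cong}
Let $\chi,\chi'$ be non-trivial, and let $\ell$ be the residue characteristic of the coefficients.
\begin{enumerate}
\item $\det V_\chi(P)=\epsilon^{-1}$.
\item If $\overline\chi\ne1$, then $V_\chi(P)$ has the same semisimplified reduction as $H^1_c(U_P,\cL_{\overline\chi})$. In particular, if $\overline\chi=\overline\chi'\neq 1$, then $V_\chi(P)$ and $V_{\chi'}(P)$ are congruent.
\item If $\chi$ has order $\ell$, then $V_\chi(P)$ is congruent to $H^1(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The involution $\tau(x,y)=(-x,1/y)$ exchanges $V_\chi$ and $V_{\chi^{-1}}$. The pairing $(a,b)\mapsto a\cup\tau^*b$ on $V_\chi$ is perfect, alternating and Galois equivariant. This proves part 1.

In the Grothendieck group of Galois modules, the Euler characteristic of $R\Gamma_c(U_P,-)$ commutes with reduction. If $\overline\chi\ne1$, only $H^1_c$ is non-zero, which gives part 2. If $\overline\chi=1$, we obtain
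\[
[\overline V_\chi]=[H^1(E,\overline\F_\ell)]+[1]-[\overline\epsilon^{-1}].
\]
In part 3 we have $\zeta_\ell\in K$, so the last two terms cancel.
\end{proof}

\begin{lemma}\label{mono}
Let $k$ be a field and $\chi:\mu_N\to k^\times$ a non-trivial character. Let $\mathcal W$ be the local system on $E^\circ(\C)$ with fibres $H^1_c(U_P,\cL_\chi)$.
\begin{enumerate}
\item The monodromy group of $\mathcal W$ contains two transvections with distinct fixed lines. In particular, it is absolutely irreducible.
\item If $P_0\in E$ has exact order $N$, then the local monodromy of $\mathcal W$ at $P_0$ is a root of unity times a transvection.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U=U_P$ and $\cL=\cL_\chi$. The monodromies of $\cL$ at the two punctures are $\zeta$ and $\zeta^{-1}$, with $\zeta\ne1$. Hence
\[
H^1_c(U,\cL)=H_1(U,\cL)=H_1^{BM}(U,\cL),
\]
and intersection pairs this space perfectly with $H_1(U,\cL^{-1})$.

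Suppose that $P$ travels once around a point $P_0\in E[2N]$. The two punctures then make one full turn about $NP_0$. Let $\gamma$ be the short arc joining them, and let $c$ be the boundary of a small disc $D$ containing $\gamma$. The system $\cL$ is trivial along $c$. Up to a scalar in $\chi(\mu_N)$, the local monodromy is the action of the Dehn twist along $c$:
\[
T(a)=a\pm\langle a,[c]^\vee\rangle[c].
\]
Here $[c]$ and $[c]^\vee$ are the classes of $c$ with coefficients in $\cL$ and $\cL^{-1}$, and $\langle[c],[c]^\vee\rangle=0$. Shrinking $c$ onto the two sides of $\gamma$ shows that $[c]$ is a unit multiple of $(1-\zeta)[\gamma]$.

The map $[-1]$ preserves $\gamma$ and exchanges $\cL$ and $\cL^{-1}$. So $[c]$ and $[c]^\vee$ vanish together. Consequently, if $[\gamma]\ne0$, then $T$ is a transvection with fixed line $k[\gamma]$. The order of $\chi(\mu_N)$ is invertible in $k$, so passing to a power removes the scalar and leaves a transvection with the same fixed line.

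For part 1, write $E(\C)=\C/(\Z\omega_1+\Z\omega_2)$. Take a general base point $P=z$ such that $2Nz$ lies inside the triangle with vertices $0,\omega_1,\omega_2$. For $\omega\in\{0,\omega_1,\omega_2\}$, let $\gamma_\omega$ be the straight arc from $\omega-Nz$ to $Nz$. These three open arcs are disjoint, and their complement in $U$ is an open disc. They therefore span $H_1^{BM}(U,\cL)$, so two of them are linearly independent. Moving $z$ in a straight line to $\omega/2N$ carries $\gamma_\omega$ to the short arc at a point of $E[2N]$. This gives the two transvections.

For part 2 we must show that $[\gamma]\ne0$. This class generates the one-dimensional space $H_1(D\cap U,\cL)$. That space injects into $H_1(U,\cL)$ provided that
\[
H_2(U,D\cap U;\cL)\cong H^0(E-D,\cL)
\]
vanishes. Letting $P$ tend to $P_0$, we see that $\cL|_{E-D}$ is the Kummer system of a function with divisor $N((-P_0)-(P_0))$. Since $2P_0$ has exact order $N$, the corresponding \'etale $\mu_N$-cover of $E$ is connected. Hence $\cL|_{E-D}$ is non-trivial, and the group vanishes.
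\end{proof}

\begin{lemma}\label{toric}
Let $v$ be a finite place of $K$, and let $P_0\in E(\overline K_v)$ have exact order $N$. For all $P\in E^\circ(\overline K_v)$ sufficiently close to $P_0$, the variety $B_P$ has potentially totally toric reduction. For such $P$ and every $\chi\ne1$, the $\ell$-adic representation $V_\chi(P)$ is ordinary if $v\mid\ell$, and has non-zero monodromy operator if $v\nmid\ell$.
\end{lemma}

\begin{proof}
The map $P\mapsto C_P$ extends to a morphism from $E$ to the coarse moduli space $\overline M_N$ of stable curves of genus $N$. Let $C_0$ be the stable curve at $P_0$.

By Lemma \ref{mono}(2), the logarithm of the local monodromy on $H^1(C_P,\C)$ has rank $N-1$. So the generalized Jacobian of $C_0$ has toric rank $N-1$. Its abelian part has dimension $1$. It is isogenous to $E$, because $E$ is a constant isogeny factor of the family. Let $t\in\{0,1\}$ be the potential toric rank of $E$ at $v$. The stable reduction of $C_0$ at $v$ then has toric rank $N-1+t$.

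The scheme $\overline M_N$ is projective over $\Z$, so its reduction map at $v$ is locally constant. For $P$ near $P_0$, the curves $C_P$ and $C_0$ therefore have the same stable reduction. Hence $B_P$ has potential toric rank $N-1=\dim B_P$.

The uniformization of $B_P$ gives a $\mu_N$-equivariant exact sequence
\[
0\to W_0\to H^1(B_P)\to W_1(-1)\to0,
\]
in which the local Galois group acts on $W_0$ and $W_1$ through finite quotients. By Lemma \ref{cong}(1), the $\chi$-parts of $W_0$ and $W_1$ each have dimension $1$. For $v\mid\ell$ this is ordinarity. For $v\nmid\ell$, the monodromy operator induces a $\mu_N$-equivariant isomorphism from the quotient to the subspace, so it is non-zero on $V_\chi$.
\end{proof}

\section{Application to modularity of elliptic curves}\label{s6}

Let $E$ be an elliptic curve without complex multiplication over a number field $K$. Call a prime $p\ge11$ \emph{suitable} if $E$ has good ordinary reduction at every $v\mid p$, and the image of $G_K$ on $E[p]$ contains $\SL_2(\F_p)$. The second condition holds for all large $p$ \cite{S72}, and the supersingular places have density zero \cite{S81}. So, among the primes that split completely in $K$, the suitable ones have relative density one.

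\begin{theorem}\label{main}
Let $p$ be suitable for $E/K$, and assume $\mathrm G(3)$, $\mathrm G(7)$ and $\mathrm G(p)$. Then $E$ is modular.
\end{theorem}

\begin{proof}
Let $N=3p$. Since $\SL_2(\F_p)$ is perfect, $p$ remains suitable over every soluble extension of $K$. By Lemma \ref{descent}, we may assume that $\zeta_{21p}\in K$ and that $E[N]\subset E(K_v)$ for all $v\mid21p$.

Choose complex characters $\chi_3$ and $\chi_p$ of $\mu_N$, of orders $3$ and $p$, and put $\chi_{3p}=\chi_3\chi_p$. Fix isomorphisms $\overline\Q_\ell\cong\C$ for $\ell=3,7,p$. Consider the three finite local systems $\mathcal W$ on $E^\circ$ given by
\[
\chi_3\bmod 7,\qquad \chi_3\bmod p,\qquad \chi_p\bmod3 .
\]
By Lemma \ref{mono}, each has absolutely irreducible geometric monodromy. The first has coefficients in $\F_7$ and determinant $1$. Its geometric monodromy is $\SL_2(\F_7)$, since any two transvections with distinct fixed lines generate that group.

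For each $v\mid21p$, choose $P_v\in E(K_v)$ of exact order $N$. Let $\Omega_v\subset\PP^1(K_v)$ be a neighbourhood of $x(P_v)$, small enough that Lemma \ref{toric} applies, with $P_0=\pm P_v$, to every point of $E^\circ$ above it.

Apply Lemma \ref{hilbert} to $x:E^\circ\to\PP^1$. We obtain a quadratic extension $L/K$ and a point $P\in E^\circ(L)$. Write $V_d=V_{\chi_d}(P)$. These compatible systems of representations of $G_L$ have the following properties.
\begin{itemize}
\item Each $V_d$ has determinant $\epsilon^{-1}$.
\item For $\ell\in\{3,7,p\}$, the $\ell$-adic member of each $V_d$ is ordinary, and has non-zero monodromy at all places above the other two primes.
\item $V_3$ mod $7$ has image $\SL_2(\F_7)$. Both $V_3$ mod $p$ and $V_p$ mod $3$ are absolutely irreducible.
\end{itemize}
Suppose that one of the $V_d$ is automorphic. The associated representation then has trivial central character, and by Lemma \ref{descent}(2) it is ordinary at $3$, $7$ and $p$. We also have $\zeta_{21p}\in L$, so absolute irreducibility over $L$ is the second hypothesis of Theorem \ref{lift}. We can now follow the chain, using Lemma \ref{cong} for the congruences.
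\begin{enumerate}
\item $V_3$ is automorphic, by Proposition \ref{seven}.
\item $V_{3p}\equiv V_3$ mod $p$, so $V_{3p}$ is automorphic by Theorem \ref{lift} with $\ell=p$.
\item $V_p\equiv V_{3p}$ mod $3$, so $V_p$ is automorphic by Theorem \ref{lift} with $\ell=3$.
\item $H^1(E_L)\equiv V_p$ mod $p$. As $p$ is suitable, $H^1(E_L,\Q_p)$ is ordinary and residually absolutely irreducible. So it is automorphic by Theorem \ref{lift} with $\ell=p$.
\end{enumerate}
By Lemma \ref{descent}, $H^1(E)$ matches a cuspidal representation $\pi$ of $\GL_2(\A_K)$ of weight $0$ at almost all places.

It remains to compare the other Euler factors. Given a finite place $v$, choose $\ell\in\{3,7\}$ with $v\nmid\ell$. By part 1 of $\mathrm G(\ell)$, the parameters of $E$ and $\pi$ at $v$ have the same semisimplification. On each side, the monodromy operator is non-zero exactly when this semisimplification has the form $\xi\oplus\xi|\cdot|$. For $\pi_v$ this holds because $\pi_v$ is generic. For $E$ it is the dichotomy between potentially multiplicative and potentially good reduction. The two parameters therefore agree, and so do the $L$-functions.
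\end{proof}

\begin{thebibliography}{HLTT}
\bibitem[ACC]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023). Numbering as cited in \cite{AKT}.
\bibitem[AKT]{AKT} P. Allen, C. Khare, J. Thorne, \emph{Modularity of $\GL_2(\F_p)$-representations over CM fields}, Camb. J. Math. 11 (2023).
\bibitem[BCGP]{BCGP} G. Boxer, F. Calegari, T. Gee, V. Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CN]{CN} A. Caraiani, J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.
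\bibitem[Dar]{Dar} H. Darmon, \emph{Modularity of fibres in rigid local systems}, Ann. of Math. 149 (1999).
\bibitem[Elk]{Elk} N. Elkies, \emph{The Klein quartic in number theory}, in The Eightfold Way, MSRI Publ. 35 (1999).
\bibitem[Ger]{Ger} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019). Numbering as cited in \cite{AKT}.
\bibitem[Har]{Har} G. Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. 89 (1987).
\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor, J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
\bibitem[KT]{KT} C. Khare, J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
\bibitem[Lan]{Lan} R. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Studies 96 (1980).
\bibitem[LH]{LH} B. Le Hung, \emph{Modularity of elliptic curves over totally real fields and CM fields not containing $\zeta_5$}, preprint (2026), as cited in \cite{MPV}.
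\bibitem[Man]{Man} J. Manoharmayum, \emph{On the modularity of certain $\GL_2(\F_7)$ Galois representations}, Math. Res. Lett. 8 (2001).
\bibitem[MPV]{MPV} D. Mocanu, A. Pacetti, L. Villagra Torcomian, \emph{On modularity of totally real rank 2 hypergeometric motives and Darmon's program}, arXiv:2612.18507.
\bibitem[OAI]{OAI} OpenAI, \emph{Modularity of elliptic curves over imaginary quadratic fields}, preprint (October 2026), github.com/openai/math.
\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[S72]{S72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem[S81]{S81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters (2008).
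\bibitem[Var]{Var} I. Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$}, Forum Math. Sigma 12 (2024).
\bibitem[Whi]{Whi} D. Whitmore, \emph{The Taylor--Wiles method for reductive groups}, preprint (2022).
\bibitem[Wil]{Wil} A. Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. 141 (1995).
\end{thebibliography}

\end{document}
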